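# Polynomial Cell-Probe Lower Bounds for Succinct Partial Match and Orthogonal Vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditional lower bounds for partial match search in nearly minimal space. A set of $n$ binary strings of length $d\ge c\lg n$ is encoded, in any way, with $r$ bits more than the information-theoretic minimum. A query asks whether some string matches a pattern with wildcards, and may read $t$ cells of $w$ bits. For all fixed $c>1$ and $\gamma>0$ we show that
$$t^2w>n^{1-1/c-\gamma}\qquad\text{or}\qquad rtw=\Omega(n\lg n).$$
Thus redundancy $n^{1-\Omega(1)}$ forces polynomial query time for words of logarithmic size. If also $d=\omega(\lg n)$ and $r\le\sqrt n$, then $t\ge n^{1/2-o(1)}$. A bound of the same form holds for online orthogonal vectors. The earlier cell-probe bounds for these problems were at most of order $d$.

## 1 Introduction

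Partial match retrieval is one of the basic problems of searching in high dimension. We store a set $X\subseteq\{0,1\}^d$ of $n$ strings and, on receiving $y\in\{0,1,*\}^d$, must decide whether
$$\text{some }x\in X\text{ has }x_i=y_i\text{ at every position with }y_i\ne *.$$
It has long been believed that a structure of small size needs $n^{\Omega(1)}$ time for this task. Here we prove this in the cell-probe model (Yao, 1981) for structures whose size is within $n^{1-\Omega(1)}$ bits of the minimum. No assumption is made on the encoding, and queries may be fully adaptive.

The problem has a large literature, but its unconditional lower bounds are small. Rivest (1976) gave algorithms taking time about $n^{1-\ell/d}$ for queries with $\ell$ specified positions, and proved optimality within a class of hashing schemes. Cell-probe bounds were obtained by Miltersen et al. (1998), Borodin et al. (1999), Jayram et al. (2004), Panigrahy et al. (2008) and Pătraşcu and Thorup (2009). Pătraşcu (2011) showed that $t$ probes require space $2^{\Omega(d/t)}$. None of these bounds on $t$ exceeds $O(d)$, which is logarithmic in the main case $d=\Theta(\lg n)$. To our knowledge nothing stronger was known even with a single word of redundancy.

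More recently, Gajulapalli et al. (2026) proved polynomial bounds for partial match and online orthogonal vectors under a non-uniform version of the Strong Exponential Time Hypothesis. They record that the unconditional bound remains $\Omega(\lg n)$ in linear space. A polynomial bound in linear space is a major open problem for every explicit query problem, and we do not obtain one. We settle the low-redundancy case for these two problems.

Section 2 sets up the model and gives a conditioning lemma. Section 3 describes a procedure for running many queries on disjoint cells and derives the bound for partial match. Section 4 treats orthogonal vectors, and Section 5 examines the dependence on the dimension and on the model. Related techniques are discussed in Section 6, and Section 7 closes with the remaining questions. All proofs are in the Appendix.

## 2 Succinct data structures

Write $\lg=\log_2$ and $\Sigma=\{0,1\}^w$. A *decision tree* of depth $t\ge1$ adaptively reads at most $t$ distinct cells of a memory state $z\in\Sigma^m$, and then accepts or rejects.

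**Definition 2.1.** A data structure with query time $t$ assigns a state in $\Sigma^m$ to each $n$-subset of $\{0,1\}^d$, and a decision tree of depth at most $t$ to each query. It is *correct on $X$* if every tree returns the right answer on the state assigned to $X$. Its *redundancy* is
$$r=mw-\lg\binom{2^d}{n}.$$

Small redundancy means that the states in use form a fairly dense subset $V$ of $\Sigma^m$. Put $r_V=mw-\lg|V|$.

### 2.1 Conditioning on part of the memory

A *face* $\Gamma\subseteq\Sigma^m$ is obtained by fixing the contents of some cells. The other cells are *free*. For a nonempty set $G\subseteq V\cap\Gamma$, let $\nu$ be the uniform distribution on $G$ and $\mu$ the uniform distribution on $\Gamma$. Under $\mu$ the free cells are independent.

We choose $G$ and $\Gamma$ so that no free cell is read often, and so that short computations barely distinguish $\nu$ from $\mu$.

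**Lemma 2.1.** *Let $V\subseteq\Sigma^m$ be nonempty, let $Q$ be a random decision tree of depth at most $t$, and let $0<\delta\le1$ and $\theta>0$. There are a face $\Gamma$ and a nonempty set $G\subseteq V\cap\Gamma$ with the following properties.*

1. *We have $\lg(|V|/|G|)\le w\,(r_V/\delta+t/\theta)$.*
2. *When $z\sim\nu$ is independent of $Q$, each free cell is read by $Q$ with probability at most $\theta$.*
3. *Suppose that $G$ is partitioned into nonempty sets $G_b$, and that $G_b\subseteq\Gamma_b$, where the face $\Gamma_b$ is obtained from $\Gamma$ by fixing at most $h$ further cells. Then*
$$\sum_b\nu(G_b)\lg\frac{\nu(G_b)}{\mu(\Gamma_b)}\le\delta h. \tag{1}$$
4. *If $E$ is the event that a given decision tree of depth at most $t$ accepts, then $\sqrt{\mu(E)}\le\sqrt{\nu(E)}+\sqrt{\delta t}$.*

*Proof.* Given in the Appendix. ∎

The faces in part 3 may overlap. This will let us condition on the identity of a stored string.

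## 3 A procedure for separating queries

A stored string $\lambda$ forces every query that matches it to accept. We consider many such queries, each of which accepts only rarely. If they behaved independently, the chance that all accept would be far below $2^{-u}$, where $u$ is the length of $\lambda$. Then no string could be stored at all. Adaptive queries may of course read common cells, and the procedure below limits the effect of this.

Let $u\ge1$, $k=u+3$ and $\varepsilon=1/32$. Suppose that each $z\in V$ represents a set $P(z)\subseteq\{0,1\}^u$, and let $S_1,\dots,S_k\subseteq\{1,\dots,u\}$ satisfy
$$|S_i\cap S_j|\le s\qquad(i\ne j).$$
For each $j$ and each $\lambda\in\{0,1\}^u$, let $Q_{j,\lambda}$ be a decision tree of depth at most $t$ that depends on $\lambda$ only through its restriction to $S_j$. For parameters $0<\alpha<1$ and $N>0$ we assume the following.

- **(A1)** If $z\in V$ and $\lambda\in P(z)$, then all the trees $Q_{1,\lambda},\dots,Q_{k,\lambda}$ accept $z$.
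- **(A2)** For each $z\in V$ and each $j$, the tree $Q_{j,\lambda}$ accepts $z$ for at most a fraction $\alpha/(64k)$ of the strings $\lambda$.
- **(A3)** For each $B\subseteq\{0,1\}^u$ with $|B|\le\alpha2^u$, at most $2^{-N}|V|$ states $z\in V$ have $P(z)\subseteq B$.

Apply Lemma 2.1 to $Q=Q_{j,\lambda}$, with $j$ and $\lambda$ uniform and independent, and with
$$\delta=\frac{\varepsilon}{t},\qquad\theta=\frac{\alpha\varepsilon^2}{k^42^st}. \tag{2}$$
For a free cell $v$, define
$$p_{j,\lambda}(v)=\nu(Q_{j,\lambda}\text{ reads }v),\qquad W_{j,\lambda}(v)=\sum_{i>j}p_{i,\lambda}(v).$$
The weight $W_{j,\lambda}(v)$ measures how much the later queries need the cell $v$. Algorithm 1 runs the queries in turn and gives each a budget for this weight.

> **Algorithm 1: Separated evaluation of $\lambda$ on a state $z\in\Gamma$**
>
> 1. Set $F=\varnothing$. Carry out steps 2 and 3 for $j=1,\dots,k$.
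> 2. Run $Q_{j,\lambda}$ on $z$. Stop this run, without reading the cell, if it requests a free cell $v$ such that either
>    - (a) $v\in F$, or
>    - (b) reading $v$ would raise the total $W_{j,\lambda}$-weight of the free cells read in this run above $\varepsilon/k$.
> 3. Add to $F$ the free cells read in this run.
> 4. Report that $\lambda$ *passes* if each of the $k$ runs either accepted or was stopped.

By (A1), every $\lambda\in P(z)$ passes when $z\in G$. Call $\lambda$ *good* if
$$\sum_j\nu(Q_{j,\lambda}\text{ accepts})\le\varepsilon
\qquad\text{and}\qquad
\sum_{i<j}\ \sum_{v\text{ free}}p_{i,\lambda}(v)\,p_{j,\lambda}(v)\le\frac{\varepsilon^2}{k}. \tag{3}$$
This property depends on $(G,\Gamma)$ but not on the individual state $z$.

**Lemma 3.1.** *At most $\alpha2^u$ strings fail to be good. Every good string $\lambda$ satisfies $\mu(\lambda\text{ passes})\le4^{-k}$.*

*Proof.* Given in the Appendix. ∎

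Condition (3) concerns only pairs of queries, yet the conclusion is exponentially small in $k$. It is small enough to be summed over all $2^u$ strings, which gives the general inequality.

**Theorem 3.1.** *Under (A1)–(A3),*
$$N-1\le32\,r_Vtw+\frac{1024\,k^42^s}{\alpha}\,t^2w. \tag{4}$$

*Proof.* Given in the Appendix. ∎

### 3.1 Choice of the sets

We need sets $S_j$ with small intersections, as in the designs of Nisan and Wigderson (1994). We use Hoeffding's (1963) inequality: a sum of $\ell$ draws from a $\{0,1\}$-valued population, with or without replacement, exceeds its mean by $a$ or more with probability at most $\exp(-2a^2/\ell)$. The same bound holds for the lower tail.

Choose $k$ subsets of size $\ell\le u$ independently and uniformly. Each intersection has mean $\ell^2/u$, and it exceeds
$$s=\ell^2/u+\sqrt{\ell\ln k} \tag{5}$$
with probability at most $k^{-2}$. There are fewer than $k^2$ pairs, so sets satisfying the intersection bound (5) exist.

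### 3.2 The bound for partial match

Taking $\ell$ slightly larger than $\lg n$ gives the main result.

**Theorem 3.2.** *Fix $c>1$ and $\gamma>0$. There is $\kappa>0$ such that the following holds for all sufficiently large $n$ and all $d\ge c\lg n$. Suppose that a partial match data structure is correct on at least half of the $n$-subsets of $\{0,1\}^d$. If*
$$t^2w\le n^{1-1/c-\gamma},$$
*then*
$$rtw\ge\kappa\,n\lg n.$$

*Proof.* Given in the Appendix. ∎

For the usual word size $w=\Theta(\lg n)$, the conclusion reads $rt=\Omega(n)$. In particular, polylogarithmic query time requires $n/\mathrm{polylog}\,n$ redundant bits.

## 4 Orthogonal vectors

An online orthogonal vectors query is a vector $y\in\{0,1\}^d$. It asks whether some $x\in X$ has $\sum_ix_iy_i=0$. This is the special case of partial match in which every specified symbol is $0$.

The standard reduction from general partial match doubles the dimension, which destroys small redundancy. We therefore apply Theorem 3.1 directly. The query $Q_{j,\lambda}$ now uses the indicator vector of the zeros of $\lambda$ within $S_j$.

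**Theorem 4.1.** *Fix $c>25$ and $\gamma>0$. There is $\kappa>0$ such that the following holds for all sufficiently large $n$ and all $d\ge c\lg n$. Suppose that an orthogonal vectors data structure is correct on at least half of the $n$-subsets of $\{0,1\}^d$. If $t^2w\le n^{1-25/c-\gamma}$, then $rtw\ge\kappa\,n\lg n$.*

*Proof.* Given in the Appendix. ∎

In these dimensions almost every input is determined by its answers, as the proof shows. So $\lg\binom{2^d}{n}$ is still the minimum space, up to $o(1)$ bits.

## 5 Sensitivity to the dimension and the model

Suppose that $w=n^{o(1)}$ and $r\le n^{1-\rho}$ for a fixed $\rho>0$. Theorem 3.2 then gives
$$t\ge n^{\min\{\rho,\ (1-1/c)/2\}-o(1)}. \tag{6}$$
The exponent is positive for every $c>1$. This range is the natural one, since in dimension $(1+o(1))\lg n$ a query specifying at least $\lg n$ positions has only $n^{o(1)}$ completions. For $\rho\ge1/2$, the exponent in (6) is half of Rivest's exponent $1-1/c$ for queries with about $\lg n$ specified positions.

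If $d=\omega(\lg n)$, then $c$ may be taken arbitrarily large. Both problems then require
$$t\ge n^{1/2-o(1)}\qquad\text{whenever }r\le\sqrt n.$$

Theorem 3.2 applies unchanged to problems that answer partial match queries on the same stored set. One example is emptiness of axis-parallel boxes. Another is approximating the $\ell_\infty$ distance from a real query point to $X$ within a factor below 3. Following Indyk (2001), replace the query symbols $0,*,1$ by $-\frac12,\frac12,\frac32$. The distance is then $\frac12$ if there is a match and $\frac32$ otherwise.

Randomized queries change the trade-off by at most a logarithmic factor.

**Corollary 5.1.** *Suppose that the encoding is deterministic, while the query algorithm tosses coins, reads at most $t$ cells, and is correct with probability at least $2/3$ for every input and query. Under the conditions on $c$, $d$ and $t^2w$ in Theorem 3.2 or Theorem 4.1, respectively, we have $rtw=\Omega(n)$.*

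*Proof.* Given in the Appendix. ∎

## 6 Discussion and related work

Product trade-offs between redundancy and time for unrestricted encodings were introduced by Gál and Miltersen (2007). Their argument applies to problems such as polynomial evaluation, where the answers form an error-correcting code. That hypothesis fails for the queries used here, since replacing one string changes only a vanishing fraction of their answers. Golynski (2009) proved trade-offs for problems with reciprocal queries, such as storing a permutation and its inverse.

More is known in the systematic model, where the input is kept verbatim beside an index. Examples are Yao's (1990) bound for function inversion and the results of Chakraborty et al. (2018) and Garg et al. (2026). Such bounds need not survive a change of encoding. Munro et al. (2012) support a permutation and its inverse in $O(\lg n/\lg\lg n)$ time with less redundancy than the systematic bound allows. In that problem each stored pair is found by two queries. Our argument uses more queries per string than the string has bits.

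Lemma 2.1 builds on two established ideas. The first is to fix cells until the remaining ones look uniform, as in Unruh (2007), Göös et al. (2016) and Coretti et al. (2018). The second is to publish frequently read cells, as in Pătraşcu and Viola (2010). Viola (2023) uses a related restriction to make many queries almost pairwise independent. Our single minimization performs both kinds of conditioning. Algorithm 1 then turns pairwise information into the exponential bound of Lemma 3.1.

## 7 Conclusions

We have shown that partial match and online orthogonal vectors need polynomially many probes when the redundancy is $n^{1-\Omega(1)}$, whatever the encoding.

Two questions remain. The first is whether the exponent $1/2$ can be raised to $1$. Our method stops there because two queries that each read $\sqrt m$ random cells are already likely to meet. The second is whether polynomial bounds hold when the redundancy is a constant fraction of the space. Bounds of that strength face known barriers from matrix rigidity and circuit complexity (Dvir et al., 2019; Viola, 2019).

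## Appendix: Proofs

**Proof of Lemma 2.1**

Consider all pairs $(G,\Gamma)$ with $\Gamma$ a face and $\varnothing\ne G\subseteq V\cap\Gamma$. Let $f(\Gamma)$ be the number of fixed cells. Let $\Lambda(G,\Gamma)\le t$ be the expected number of free cells read by $Q$ on an independent uniform state in $G$. Among these finitely many pairs, choose one that minimizes
$$\Phi(G,\Gamma)=\lg\frac{|\Gamma|}{|G|}+\delta f(\Gamma)+\frac{\delta}{\theta}\Lambda(G,\Gamma).$$
All three terms are nonnegative. Comparison with $(V,\Sigma^m)$ gives $\Phi(G,\Gamma)\le r_V+\delta t/\theta$. Since $w/\delta\ge1$,
$$\lg\frac{|V|}{|G|}\le wf(\Gamma)+\lg\frac{|\Gamma|}{|G|}\le\frac w\delta\,\Phi(G,\Gamma),$$
which proves part 1.

Take a partition as in part 3, and let $D$ be the left side of (1). For each part,
$$\lg\frac{|\Gamma_b|}{|G_b|}=\lg\frac{|\Gamma|}{|G|}-\lg\frac{\nu(G_b)}{\mu(\Gamma_b)}.$$
Fixing more cells cannot increase the number of free cells read on a given state. Hence
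$$\Delta=\Lambda(G,\Gamma)-\sum_b\nu(G_b)\Lambda(G_b,\Gamma_b)\ge0.$$
By minimality, $\Phi(G_b,\Gamma_b)\ge\Phi(G,\Gamma)$ for every $b$. Averaging with weights $\nu(G_b)$ yields
$$D+\frac\delta\theta\,\Delta\le\delta h. \tag{7}$$
This proves part 3.

For part 2, partition $G$ by the content of a free cell $v$, and let $\Gamma_b$ fix that cell. Then $h=1$, and $D\ge0$ because it is a relative entropy. Also $\Delta$ is exactly the probability that $Q$ reads $v$. So (7) gives $\Delta\le\theta$.

For part 4, partition $G$ by the leaf that the given tree reaches. Let $\Gamma_b$ be the set of states in $\Gamma$ that reach the leaf $b$. Write $\nu_b$ and $\mu_b$ for the probabilities of this leaf. Then (1) gives $D\le\delta t$, and Jensen's inequality gives
$$\sum_b\big(\sqrt{\nu_b}-\sqrt{\mu_b}\big)^2=2-2\sum_b\sqrt{\nu_b\mu_b}\le-2\ln\sum_b\sqrt{\nu_b\mu_b}\le D\ln2\le\delta t,$$
where the sums run over all leaves. The triangle inequality in $\ell_2$, restricted to the accepting leaves, finishes the proof. ∎

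**Proof of Lemma 3.1**

Let $\lambda$ be uniform. By (A2), the first sum in (3) has expectation at most $\alpha/64=\alpha\varepsilon/2$. By Markov's inequality it exceeds $\varepsilon$ with probability at most $\alpha/2$.

For the second sum, fix $i<j$ and let $\sigma$ be the restriction of $\lambda$ to $S_i\cap S_j$. Given $\sigma$, the restrictions of $\lambda$ to $S_i$ and $S_j$ are independent. Hence so are $p_{i,\lambda}(v)$ and $p_{j,\lambda}(v)$.

Part 2 of Lemma 2.1 gives $\mathbb E\,p_{j,\lambda}(v)\le k\theta$. Each value of $\sigma$ has probability at least $2^{-s}$, so
$$\mathbb E[p_{j,\lambda}(v)\mid\sigma]\le2^sk\theta.$$
Since $\sum_vp_{i,\lambda}(v)\le t$, we obtain from (2)
$$\mathbb E\sum_vp_{i,\lambda}(v)p_{j,\lambda}(v)\le2^sk\theta t=\frac{\alpha\varepsilon^2}{k^3}.$$
There are at most $k^2/2$ pairs. By Markov's inequality, the second condition in (3) therefore fails with probability at most $\alpha/2$. This proves the first assertion.

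Now fix a good $\lambda$ and drop it from the notation. Fix any possible record of the first $j-1$ runs, consisting of the set $F$ of free cells read and their contents. For $i<j$ we have $p_j\le W_i$, and the free cells read in run $i$ have $W_i$-weight at most $\varepsilon/k$. Therefore
$$\sum_{v\in F}p_j(v)\le\frac{(j-1)\varepsilon}{k}\le\varepsilon. \tag{8}$$

With this set $F$ held fixed, run $j$ is a decision tree of depth at most $t$ that reads no cell of $F$. Let $E$ be the event that it accepts or is stopped. We first bound $E$ under $\nu$, *without* conditioning on the record. If $E$ occurs, the uninterrupted tree $Q_j$ does one of three things.

- It accepts. By (3), this has probability at most $\varepsilon$.
- It reads a cell of $F$. By (8), this has probability at most $\varepsilon$.
- It reads free cells of total $W_j$-weight greater than $\varepsilon/k$. The expected weight is $\sum_vp_j(v)W_j(v)\le\varepsilon^2/k$ by (3), so this has probability at most $\varepsilon$.

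Thus $\nu(E)\le3\varepsilon$. Since $\delta t=\varepsilon$, part 4 of Lemma 2.1 gives
$$\mu(E)\le(1+\sqrt3)^2\varepsilon<8\varepsilon=\tfrac14.$$

The states in $\Gamma$ that produce the fixed record are exactly those with the recorded contents on $F$. The event $E$ does not depend on these cells, and $\mu$ is a product measure. So the conditional $\mu$-probability of $E$ given the record is also at most $1/4$. Multiplying over $j=1,\dots,k$ proves the second assertion. ∎

**Proof of Theorem 3.1**

Suppose that (4) fails. By (2), its right side equals $w(r_V/\delta+t/\theta)$. Part 1 of Lemma 2.1 then gives $|G|\ge2^{1-N}|V|$.

Apply (A3) to the set of strings that are not good, which has size at most $\alpha2^u$ by Lemma 3.1. It follows that
$$G'=\{z\in G:\ P(z)\text{ contains a good string}\}$$
has measure $g=\nu(G')\ge1/2$.

For $z\in G'$, let $\lambda(z)$ be the lexicographically first good string in $P(z)$. It passes on $z$, by (A1). Partition $G'$ according to the label
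$$b=\big(\lambda(z),\ \text{the record of Algorithm 1 for }\lambda(z)\text{ on }z\big).$$
Let $\Gamma_b$ be obtained from $\Gamma$ by fixing the cells in this record to their recorded contents. At most $kt$ further cells are fixed.

For a given $\lambda$, the faces belonging to different records are disjoint, and $\lambda$ passes on each of them. Lemma 3.1 therefore gives
$$\sum_b\mu(\Gamma_b)\le2^u4^{-k}=2^{-(u+6)}.$$

If $G\setminus G'$ is nonempty, add it as one more part, with face $\Gamma$. By the log-sum inequality, the left side of (1) is at least
$$g\lg\big(g\,2^{u+6}\big)+(1-g)\lg(1-g)\ \ge\ \frac{u+6}{2}-1.$$
The right side of (1) is $\delta kt=(u+3)/32$, which is smaller. This is a contradiction. ∎

**Proof of Theorem 3.2**

Put $L=\lg n$, $u=\lceil cL\rceil\le d$ and $k=u+3$. Choose a constant $\eta>0$ so small that
$$1+2\eta<c\qquad\text{and}\qquad\frac{(1+2\eta)^2}{c}+\eta<\frac1c+\gamma. \tag{9}$$
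Let $\alpha=n^{-\eta}$ and $\ell=\lceil(1+2\eta)L\rceil$. Section 3.1 provides sets $S_1,\dots,S_k$ of size $\ell$ with
$$2^s=n^{(1+2\eta)^2/c+o(1)}.$$

Let $V$ consist of the states assigned to inputs on which the structure is correct. Queries without wildcards determine the input, so distinct such inputs have distinct states. Hence $r_V\le r+1$.

If $z\in V$ encodes $X$, let $P(z)$ be the projection of $X$ onto the first $u$ coordinates. Let $Q_{j,\lambda}$ be the tree for the query that agrees with $\lambda$ on $S_j$ and has wildcards elsewhere. We check the three conditions.

- Condition (A1) is immediate.
- At most $n$ patterns on $S_j$ occur in $X$. So $Q_{j,\lambda}$ accepts for at most a fraction $n2^{-\ell}\le n^{-2\eta}$ of the strings $\lambda$. This is at most $\alpha/(64k)$ for large $n$, which gives (A2).
- If $|B|\le\alpha2^u$, the preimage of $B$ in $\{0,1\}^d$ has density at most $\alpha$. It therefore contains at most a fraction $\alpha^n$ of all $n$-subsets. Since $V$ represents at least half of the $n$-subsets, (A3) holds with $N=\eta nL-1$.

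By (9) and the assumption on $t^2w$, the last term of (4) is $o(n)$. Theorem 3.1 gives
$$32(r+1)tw\ge\eta nL-o(n).$$
Finally $tw\le t^2w\le n$, so $rtw\ge(\eta/64)\,nL$ for large $n$. ∎

**Proof of Theorem 4.1**

Define $L$, $u$ and $k$ as above. Fix $0<\eta<\min\{\gamma,1/100\}$, and put $\alpha=n^{-\eta}$ and $\ell=\lceil5L\rceil$. Section 3.1 provides sets $S_j$ of size $\ell$ with $2^s=n^{25/c+o(1)}$.

Call $X$ *regular* if both of the following hold.

- (a) Every $x\in X$ has at least $(1+2\eta)L$ ones in every $S_j$.
- (b) No member of $X$ is coordinatewise at most another member.

Let $X$ be a uniform $n$-subset. By Hoeffding's inequality, (a) fails for a given member and a given $j$ with probability at most
$$\exp\Big(-\big(\tfrac25(1.48)^2-o(1)\big)L\Big)\le n^{-1.2}$$
for large $n$. Condition (b) fails with probability at most $n^2(3/4)^d$. A union bound shows that $X$ is regular with probability $1-o(1)$.

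Let $V$ consist of the states assigned to regular inputs on which the structure is correct. For large $n$, these inputs make up at least a quarter of all inputs. A query $y$ is accepted exactly when its complement dominates a member of $X$. By (b), the members of $X$ are the minimal complements of accepted queries. Thus the encoding is injective on these inputs, and $r_V\le r+2$.

Define $P(z)$ as before, and let $Q_{j,\lambda}$ be the tree for the indicator vector of $\{i\in S_j:\lambda_i=0\}$. We again check the three conditions.

- A string whose projection is $\lambda$ is orthogonal to this vector, which gives (A1).
- A fixed $x\in X$ is orthogonal to it exactly when $\lambda$ equals $1$ at every one of $x$ in $S_j$. For uniform $\lambda$, this has probability at most $n^{-1-2\eta}$ by (a). Summing over $X$ gives (A2) for large $n$.
- The previous counting argument gives (A3) with $N=\eta nL-2$.

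Since $\eta<\gamma$, the last term of (4) is $o(n)$. Hence $32(r+2)tw\ge\eta nL-o(n)$, and the conclusion follows as before. ∎

**Proof of Corollary 5.1**

Apart from establishing injectivity, the last two proofs use only queries supported on the first $u=\lceil c\lg n\rceil$ coordinates. There are at most $3^u$ such queries. Injectivity still holds, because the memory state determines the more probable answer to every query.

Repeat each query $O(u)$ times and take the majority, so that its error probability is at most $3^{-u}/2$. For every input, all the relevant queries are then simultaneously correct with probability at least $1/2$. By averaging, some fixed choice of the coins makes them all correct on at least half of the inputs.

The resulting trees have depth $t'=O(t\lg n)$. For large $n$, they satisfy the required bound on $t'^2w$ with $\gamma/2$ in place of $\gamma$. The preceding proofs give $rt'w=\Omega(n\lg n)$, and so $rtw=\Omega(n)$. ∎

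## References

Borodin, A., Ostrovsky, R. and Rabani, Y. (1999). Lower bounds for high dimensional nearest neighbor search and related problems. *STOC*.

Chakraborty, D., Kamma, L. and Larsen, K. G. (2018). Tight cell probe bounds for succinct Boolean matrix-vector multiplication. *STOC*; arXiv:1711.04467.

Coretti, S., Dodis, Y., Guo, S. and Steinberger, J. (2018). Random oracles and non-uniformity. *EUROCRYPT*.

Dvir, Z., Golovnev, A. and Weinstein, O. (2019). Static data structure lower bounds imply rigidity. *STOC*.

Gajulapalli, K., Golovnev, A., King, S. and Saraogi, S. (2026). Online orthogonal vectors revisited. arXiv:2605.04798.

Gál, A. and Miltersen, P. B. (2007). The cell probe complexity of succinct data structures. *Theoretical Computer Science*, 379.

Garg, S., He, S., Li, Y., Papakonstantinou, P. A. and Yang, X. (2026). Systematic data structure lower bounds via the query-with-sketch model. arXiv:2609.18024.

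Golynski, A. (2009). Cell probe lower bounds for succinct data structures. *SODA*.

Göös, M., Lovett, S., Meka, R., Watson, T. and Zuckerman, D. (2016). Rectangles are nonnegative juntas. *SIAM Journal on Computing*, 45.

Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. *Journal of the American Statistical Association*, 58.

Indyk, P. (2001). On approximate nearest neighbors under $\ell_\infty$ norm. *Journal of Computer and System Sciences*, 63.

Jayram, T. S., Khot, S., Kumar, R. and Rabani, Y. (2004). Cell-probe lower bounds for the partial match problem. *Journal of Computer and System Sciences*, 69.

Miltersen, P. B., Nisan, N., Safra, S. and Wigderson, A. (1998). On data structures and asymmetric communication complexity. *Journal of Computer and System Sciences*, 57.

Munro, J. I., Raman, R., Raman, V. and Rao, S. S. (2012). Succinct representations of permutations and functions. *Theoretical Computer Science*, 438.

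Nisan, N. and Wigderson, A. (1994). Hardness vs randomness. *Journal of Computer and System Sciences*, 49.

Panigrahy, R., Talwar, K. and Wieder, U. (2008). A geometric approach to lower bounds for approximate near-neighbor search and partial match. *FOCS*.

Pătraşcu, M. (2011). Unifying the landscape of cell-probe lower bounds. *SIAM Journal on Computing*, 40; arXiv:1010.3783.

Pătraşcu, M. and Thorup, M. (2009). Higher lower bounds for near-neighbor and further rich problems. *SIAM Journal on Computing*, 39.

Pătraşcu, M. and Viola, E. (2010). Cell-probe lower bounds for succinct partial sums. *SODA*.

Rivest, R. L. (1976). Partial-match retrieval algorithms. *SIAM Journal on Computing*, 5.

Unruh, D. (2007). Random oracles and auxiliary input. *CRYPTO*.

Viola, E. (2019). Lower bounds for data structures with space close to maximum imply circuit lower bounds. *Theory of Computing*, 15.

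Viola, E. (2023). New sampling lower bounds via the separator. *CCC*.

Yao, A. C. (1981). Should tables be sorted? *Journal of the ACM*, 28.

Yao, A. C. (1990). Coherent functions and program checkers. *STOC*.
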